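# Navier–Stokes regularity in the endpoint critical spaces, with improved quantitative bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finite-energy solutions of the Navier–Stokes equations in $\mathbb R^d$, $d\ge3$, that are bounded in the largest critical space $\dot B^{-1}_{\infty,\infty}$. We prove that such a solution is regular at $(x_0,t_0)$ whenever $u(t_0)$ is weakly small near $x_0$ at a single scale. This extends the criteria of Escauriaza–Seregin–Šverák and Dong–Du to $VMO^{-1}$ and to $\dot B^{-1}_{\infty,q}$, $q<\infty$. We also remove one exponential from the quantitative bounds of Tao ($d=3$) and Palasek ($d\ge4$), under weaker hypotheses than theirs.

## 1. Introduction

We study
$$\partial_tu-\Delta u+\operatorname{div}(u\otimes u)+\nabla P=0,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^d,\ d\ge3 .$$
A *weak solution* on a compact interval $I$ is a distributional solution in $C_w(I;L^2)\cap L^2(I;H^1)$. Every Leray–Hopf solution is one.

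Write $G_r=e^{r^2\Delta}$, and use the same symbol for its kernel. For $d<p\le\infty$ and $1\le q\le\infty$, the critical Besov norms are
$$\|f\|_{\dot B^{-1+d/p}_{p,q}}=\big\|\,r^{1-d/p}\|G_rf\|_{L^p}\big\|_{L^q((0,\infty),\,dr/r)} .$$
These spaces increase with $p$ and $q$, and they contain $L^d$ if $q\ge d$. The largest, $\dot B^{-1}_{\infty,\infty}$, also contains $L^{d,\infty}$, the critical Morrey spaces and $BMO^{-1}$. By weak continuity and Fatou's lemma, a Besov bound on $u(t)$ for almost every $t$ holds for every $t$.

### Previously known results

**Regularity criteria.** Escauriaza, Seregin and Šverák [ESS] proved that Leray–Hopf solutions in $L^\infty_tL^3_x$ are smooth when $d=3$. Dong and Du [DD] extended this to $L^\infty_tL^d_x$ for all $d\geq3$; see also [DW]. Gallagher, Koch and Planchon [GKP] ($d=3$) and Li and Wang [LW] ($d\ge4$) replaced $L^d$ by $\dot B^{-1+d/p}_{p,q}$ with $p,q<\infty$.

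For $d=3$, a bound along a sequence of times suffices [Se, Al]. Albritton and Barker [AB] also allow $q=\infty$, still with $p<\infty$, if the final profile vanishes under rescaling.

The results for $p=\infty$ need a further hypothesis: a small norm or small jumps in time [CS, HL], axial symmetry [SZ], or control of one velocity component in a space with $p,q<\infty$ [WZ].

**Quantitative bounds.** Suppose $\|u\|_{L^\infty_tL^d_x}\le A$. For $d=3$, Tao [T] proved $\sqrt t\,\|u(t)\|_\infty\le\exp\exp\exp(A^C)$. For $d\ge4$, Palasek [P2] proved the same with four exponentials. Three-dimensional variants involving $L^{3,\infty}$ and $\dot B^{-1+3/p}_{p,\infty}$, again with three exponentials, are in [BP, HNNZ]. Two exponentials were known under axial symmetry or for norms weighted by the distance to an axis [P1, OP].

### New results

Let $\mathcal S_A(I)$ be the set of weak solutions on $I$ such that $\|G_ru(t)\|_\infty\le A/r$ for all $r>0$ and $t\in I$. That is, $\|u\|_{L^\infty_t\dot B^{-1}_{\infty,\infty}}\le A$. For $z=(x,t)$ let $Q(z,r)=B(x,r)\times(t-r^2,t]$.

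**Theorem 1.** *For every $d\ge3$ and $A>0$ there is $\delta\in(0,1)$ with the following property. If $u\in\mathcal S_A([t_0-r^2,t_0])$ and*
$$r\sup_{B(x_0,r)}|G_ru(t_0)|\le\delta,$$
*then $|u|\le(\delta r)^{-1}$ on $Q((x_0,t_0),\delta r)$.*

**Corollary 2.** *Let $d\geq 3$ and let $u\in L^\infty(0,T;\dot B^{-1}_{\infty,\infty})$ be a weak solution. If $t_0\in(0,T]$ and*
$$\liminf_{r\to0}\,r\|G_ru(t_0)\|_\infty=0,\tag{1.1}$$
*then $\|u(t)\|_\infty$ is bounded for $t$ near $t_0$. In particular, $u$ is smooth on $\mathbb R^d\times(0,T]$ in each of these cases:*

- *$u\in L^\infty(0,T;\dot B^{-1}_{\infty,q})$ for some $q<\infty$;*
- *$u\in L^\infty(0,T;BMO^{-1})$ and $u(t)\in VMO^{-1}$ for every $t\in(0,T]$.*

**Theorem 3.** *Let $u$ be a weak solution on $[0,T]$, and let $A\ge2$, $2\le q<\infty$ and $0<t\le T$.*

*(a) If $d\ge3$ and $\|u\|_{L^\infty_t\dot B^{-1}_{\infty,q}}\le A$, then, with $C=C(d,q)$,*
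$$\sqrt t\,\|u(t)\|_\infty\le\exp\exp\exp(A^{C}).$$

*(b) If $d=3$, $3<p<\infty$ and $\|u\|_{L^\infty_t\dot B^{-1+3/p}_{p,\infty}}\le A$, then, with $C=C(p,q)$,*
$$\sqrt t\,\|u(t)\|_\infty\le2\exp\Big(e^{A^C}\|u(t)\|^q_{\dot B^{-1}_{\infty,q}}\Big).$$
*In particular, a bound $A$ in $L^\infty_tL^3_x$ or in $L^\infty_t\dot B^{-1+3/p}_{p,q}$ gives $\sqrt t\,\|u(t)\|_\infty\le\exp\exp(A^C)$.*

If a classical finite-energy solution first blows up at time $T$, then $\|u(t)\|_\infty\ge c(T-t)^{-1/2}$ by Leray's lower bound. Theorem 3 therefore gives, for some $c>0$,
$$\limsup_{t\uparrow T}\frac{\|u(t)\|_{L^3(\mathbb R^3)}}{(\log\log\frac1{T-t})^{c}}=\infty,\qquad
\limsup_{t\uparrow T}\frac{\|u(t)\|_{\dot B^{-1}_{\infty,q}(\mathbb R^d)}}{(\log\log\log\frac1{T-t})^{c}}=\infty .$$

Theorem 3(a) contains the smoothness and decay assertions of [DD]. Under their hypothesis, $u\in L^{d+2}_{t,x}$ and uniqueness then follow from the local theory near $t=0$, as in [DD].

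Unlike [Se, Al, AB], we need the critical bound on a whole time interval. We do not exclude singularities in $L^\infty_t\dot B^{-1}_{\infty,\infty}$. We show that any such singularity leaves a trace in $u(t_0)$ at every small scale.

### Method

The use of backward uniqueness and unique continuation for the vorticity comes from [ESS]. The idea of counting scales at the final time comes from [T]. Those arguments need a regular exterior region or a wide regular annulus, and a bound with $p=\infty$ supplies neither after rescaling.

For Theorem 1 we start instead from one small regular ball. We enlarge it by a continuity argument, using a Carleman weight adapted to its moving boundary.

For Theorem 3 we replace Tao's annulus, which may be exponentially far away, by a regular ball that touches the outermost point of concentration. This saves an exponential. The traces found at different scales may lie at unrelated points, so we sum them in frequency.

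## 2. Energy estimates and ε-regularity

Constants $c,C$ depend only on $d$ unless stated otherwise. We may assume that $A$ exceeds a large dimensional constant. The classes $\mathcal S_A$ are invariant under translations and under the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$.

Let $\mathcal L=\partial_t-\Delta$ and $\omega_{ij}=\partial_iu_j-\partial_ju_i$. Then $\Delta u=\operatorname{div}\omega$ and, where $u$ is regular,
$$\mathcal L\omega_{ij}=-u\cdot\nabla\omega_{ij}-\partial_iu_k\,\omega_{kj}-\partial_ju_k\,\omega_{ik}.\tag{2.1}$$

We use two classical facts.

**(S)** *Interior regularity* [Sr]. If a weak solution satisfies $|u|\le\alpha/r$ on $Q(z,r)$ with $\alpha\le1$, then $|\nabla^ku|\le C_k\alpha r^{-1-k}$ on $Q(z,r/2)$. By weak continuity this holds on every time slice. By (2.1), each $\nabla^k\omega$ is Lipschitz in $(x,t)$ there.

**(U)** *Unique continuation* ([ESS, §4], [EF]). Let $O\subset\mathbb R^d$ be open and connected, and let $J$ be an open interval. Suppose that a vector-valued function $f$ has $f,\nabla f,\nabla^2f,\partial_tf$ bounded on $O\times J$, and that $|\mathcal Lf|\le C'(|f|+|\nabla f|)$ there for some $C'$. If $f$ vanishes on $B\times J$ for some ball $B\subset O$, then $f=0$ on $O\times J$.

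Put $w_r(x)=r(r^2+|x|^2)^{-(d+1)/2}$ and $w=w_1$. We have
$$|\nabla w|+|\Delta w|\le Cw,\qquad w(x+y)\le C(1+|y|)^{d+1}w(x),\qquad w_r*w\le Cw\quad(r\le1).$$
Define
$$E_r=w_r*|u|^2,\qquad D_r=w_r*|\nabla u|^2,\qquad X((x,t),r)=\int_{t-r^2}^tE_r(x,\tau)\,d\tau .$$
The quantity $X$ is scale invariant and continuous in its arguments. The properties of $w$ give
$$X((x,t),r)\le C\Big(1+\frac{|x-x'|}r\Big)^{d+1}X((x',t),r),\tag{2.2}$$
$$\int w(x)X((x,t),r)\,dx\le Cr^2\sup_{[t-r^2,t]}E_1(0,\cdot)\qquad(r\le1).\tag{2.3}$$

The next lemma rests on the refined Sobolev inequality of [GMO], which was used for local energy bounds in [SZ].

**Lemma 4.** *Let $u\in\mathcal S_A(I)$. Then:*

*(i) $\partial_tE_r+D_r\le CA^2r^{-2}E_r$;*

*(ii) $E_r(x,t)\le CA^4r^{-2}$ if $[t-r^2,t]\subset I$;*

*(iii) $\int_{t-r^2}^tw_r*(|\nabla u|^2+|u|^4)\,d\tau\le CA^8r^{-2}$ if $[t-2r^2,t]\subset I$;*

*(iv) $w_r*|u-G_{\nu r}u|^2\le C\nu^2r^2D_r$ for $0<\nu\le1$.*

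*Proof.* Since $\partial_\lambda G_\lambda u=2\lambda G_\lambda\operatorname{div}\omega$ and $\lambda|\nabla G_\lambda|\le CG_{2\lambda}$,
$$|u-G_\rho u|\le C\int_0^\rho G_{2\lambda}|\omega|\,d\lambda .\tag{2.4}$$
Use $|G_\rho u|\le A/\rho$ and optimize in $\rho$. This gives $|u|^2\le CA\sup_\lambda G_\lambda|\omega|$, so $u\in L^4_{t,x}$ by the maximal theorem. Hence $P=R_iR_j(u_iu_j)\in L^2_{t,x}$, where $R_i$ are the Riesz transforms, and $\partial_tu\in L^2_tH^{-1}_x$. Duhamel's formula and the weighted energy identity below are therefore valid.

Take $r=1$ and $x=0$. Write $E=E_1(0,t)$, $D=D_1(0,t)$, and $\|\cdot\|_w$ for the norm of $L^2(w\,dx)$.

Suppose a sublinear operator $\mathcal T$ is bounded on $L^2$ and satisfies $|\mathcal Tf(x)|\le C(w*|f|)(x)$ whenever $f=0$ on $B(x,1)$. Then $\mathcal T$ is bounded on $L^2(w)$. To see this, split $f$ into near and far parts for each unit cube, and use $(w*|f|)^2\le Cw*|f|^2$ and $w*w\le Cw$. This applies to
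$$G_1,\qquad \sup_{\lambda\le2}G_\lambda|\cdot|,\qquad (1-G_1)R_iR_j=\partial_i\partial_j\int_0^1e^{\tau\Delta}d\tau,\qquad \nabla G_1R_iR_j .$$

Let $m=\sup_{\lambda\le2}G_\lambda|\omega|$. Then $\|m\|_w^2\le CD$, and (2.4) gives (iv). Taking $\rho=\min\{1,(A/m)^{1/2}\}$ in (2.4) gives $|u|^2\le CA(m+|G_1u|)$. With $P_1=(1-G_1)P$ and $P_2=G_1P$, we obtain
$$\||u|^2\|_w+\|P_1\|_w+\|\nabla P_2\|_w\le CA(D+E)^{1/2}.\tag{2.5}$$
Testing the equation with $wu$ yields
$$E'+2D=\int\Big(|u|^2\Delta w+(|u|^2+2P_1)\,u\cdot\nabla w-2w\,u\cdot\nabla P_2\Big)\le CE+CA(D+E)^{1/2}E^{1/2}.$$
Young's inequality gives (i).

By Cauchy–Schwarz and (2.5), $E^2\le CA^2(D+E)$. Hence $E'\le CA^2E-cA^{-2}E^2$, which forces $E\le CA^4$ after one unit of time. This is (ii). Finally, (iii) follows by integrating (i) and using (ii) and (2.5). ∎

For $L^\infty_tL^d_x$ solutions, criteria like the following appear in [DD, DW, P2].

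**Lemma 5.** *There is $\varepsilon_0=A^{-C}$ such that, if $u\in\mathcal S_A([t-r^2,t])$, $z=(x,t)$ and $X(z,r)\le\varepsilon_0$, then*
$$|\nabla^ku|\le C_kX(z,r)^{1/2}r^{-1-k}\quad\text{on }Q(z,r/4),\qquad k\geq0 .$$

*Proof.* Take $z=0$ and $r=1$. Put $\theta=A^{-2}$ and $\nu=A^{-d-3}$, and suppose $X:=X(0,1)\le\nu^{2d+2}$. Choose $\tau_0\in[-1,-\frac12]$ with $E_1(0,\tau_0)\le2X$. By Lemma 4(i),
$$\sup_{[\tau_0,0]}E_1(0,\cdot)+\int_{\tau_0}^0D_1(0,\tau)\,d\tau\le CA^2X.\tag{2.6}$$
Let $\mathbb P$ be the Leray projection. The kernel of $e^{\tau\Delta}\mathbb P\operatorname{div}$ is bounded by $C(\tau+|y|^2)^{-(d+1)/2}$. For $|y|\le1$, $-\frac14\le t\le0$ and $0<\lambda\le1$, Duhamel's formula from time $\tau_0$ gives
$$|G_\lambda u(y,t)|\le CX^{1/2}+C\int_{-1}^t\!\int\frac{|u(y',\tau)|^2\,dy'\,d\tau}{(\lambda^2+t-\tau+|y-y'|^2)^{(d+1)/2}}.\tag{2.7}$$
In particular, $|G_\nu u(y,t)|\le CX^{1/2}+C\nu^{-d-1}X\le CX^{1/2}$.

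We now estimate $X(0,\theta)$. Outside $B_1$ use $w_\theta\le C\theta w$. Inside $B_1$ write $u=(u-G_\nu u)+G_\nu u$, and for the first piece use $w_\theta\le\theta^{-d}w$ and Lemma 4(iv). With (2.6) this gives
$$X(0,\theta)\le C\big(\theta^3A^2+\theta^{-d}\nu^2A^2+\theta^2\big)X\le C\theta^2X\le\theta^{3/2}X .$$
By scaling and induction, $X(0,\theta^k)\le\theta^{3k/2}X$.

Return to (2.7) at $(y,t)=(0,0)$. For $\theta^{2k+2}\le-\tau\le\theta^{2k}$, the kernel is at most $\theta^{-d-1-k}w_{\theta^k}(y')$. Hence, uniformly in $\lambda$,
$$|G_\lambda u(0,0)|\le CX^{1/2}+C\theta^{-d-1}\sum_{k\ge0}\theta^{k/2}X\le CX^{1/2}.$$

Set $\varepsilon_0=\nu^{2d+3}$. Every $z'\in Q(0,\frac12)$ satisfies $X(z',\frac12)\le CX$. So if $X\le\varepsilon_0$, the argument applies at every such $z'$. Letting $\lambda\to0$ gives $|u|\le CX^{1/2}$ on $Q(0,\frac12)$. Now apply (S). ∎

## 3. A Carleman inequality

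The commutator computation below is standard; compare [ESS] and [T, §4]. The new input is the choice of weights in Sections 4 and 5. For a function $\varphi(x,t)$ put
$$V=|\nabla\varphi|^2+\varphi_t,\qquad W=\varphi_{tt}+4\nabla\varphi\cdot\nabla\varphi_t+4\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi .$$

**Lemma 6.** *There is $c_0=c_0(d)\in(0,1)$ with the following property. Let $\chi:\mathbb R^d\times[t_-,0]\to[0,1]$ be smooth with compact support. Near $\operatorname{supp}\chi$, let $\varphi$ and $\mu>0$ be smooth, and let $u$ be a solution whose spatial derivatives of each order are bounded. Assume that on $\operatorname{supp}\chi$*
$$|\nabla\varphi|^2\le2V,\qquad4\nabla^2\varphi\ge-\mu\,\mathrm{Id},\qquad W\ge3\mu V+3\mu^2+\Delta\mu,\tag{3.1}$$
$$|u|^2+|\nabla u|\le c_0\mu.\tag{3.2}$$
*Put $v=e^\varphi\chi\omega$ and $g=(|\mathcal L\chi|+\mu^{1/2}|\nabla\chi|)|\omega|+2|\nabla\chi||\nabla\omega|$. Then*
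$$\iint\mu^2|v|^2\le3\iint e^{2\varphi}g^2+\int_{t=0}V|v|^2+\int_{t=t_-}|\nabla v|^2 .$$

*Proof.* Let $f=\chi\omega$. Then $e^\varphi\mathcal Lf=\mathsf Sv+\mathsf Av$, where
$$\mathsf S=-\Delta-V,\qquad \mathsf A=\partial_t+2\nabla\varphi\cdot\nabla+\Delta\varphi .$$
Note that $W=V_t+2\nabla\varphi\cdot\nabla V-\Delta^2\varphi$. Integration by parts in $x$ gives
$$2\int\mathsf Sv\cdot\mathsf Av=\frac d{dt}\int\big(|\nabla v|^2-V|v|^2\big)+\int\big(4\nabla^2\varphi(\nabla v,\nabla v)+W|v|^2\big),$$
$$\int|\mathsf Sv|^2\ge\int\big(2\mu v\cdot\mathsf Sv-\mu^2|v|^2\big)=\int\big(2\mu|\nabla v|^2-(\Delta\mu+2\mu V+\mu^2)|v|^2\big).$$
Add these and use (3.1):
$$\int e^{2\varphi}|\mathcal Lf|^2\ge\frac d{dt}\int\big(|\nabla v|^2-V|v|^2\big)+\int\big(\mu|\nabla v|^2+(\mu V+2\mu^2)|v|^2\big).$$

For small $c_0$, (2.1) and (3.2) give $|\mathcal Lf|\le\frac14(\mu^{1/2}|\nabla f|+\mu|f|)+g$. Also $e^{2\varphi}|\nabla f|^2\le2|\nabla v|^2+4V|v|^2$. Hence
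$$e^{2\varphi}|\mathcal Lf|^2\le\tfrac38\mu|\nabla v|^2+\big(\tfrac34\mu V+\tfrac3{16}\mu^2\big)|v|^2+3e^{2\varphi}g^2 .$$
Combine the last two displays, integrate in time, and use $V\ge0$. ∎

Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,\frac32]$ and $1$ on $[2,\infty)$.

## 4. Proof of Theorem 1 and Corollary 2

### 4.1. Small vorticity implies small velocity

**Lemma 7.** *For every $\eta>0$ there is $\gamma=\gamma(d,A,\eta)>0$ such that, for $u\in\mathcal S_A([t-2r^2,t])$ and $z=(x,t)$,*
$$r^{2-d}\iint_{Q(z,r)}|\omega|^2\le\gamma\quad\Longrightarrow\quad X(z,r)\le\eta .$$

*Proof.* Otherwise there are $u_n\in\mathcal S_A([-2,0])$ with $\iint_{Q(0,1)}|\omega_n|^2\to0$ and $X_n(0,1)>\eta$.

By Lemma 4 and (2.5), on $[-1,0]$ the sequence $u_n$ is bounded in $L^2_tH^1_{loc}$, and $\partial_tu_n$ is bounded in $L^2_tH^{-1}_{loc}$. By the Aubin–Lions lemma, a subsequence converges in $L^2_{loc}(\mathbb R^d\times[-1,0])$ to a distributional solution $u$.

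The bounds $E_1\le CA^4$ and $\|G_ru(t)\|_\infty\le A/r$ pass to the limit for almost every $t$. The first is uniform in $x$, so it controls the tails of the weighted integrals. Thus $X_n(z,r)\to X(z,r)$ for all admissible $z$ and $r$. In particular $X(0,1)\ge\eta$, while $\omega=0$ on $Q(0,1)$.

Fix $t\in(-1,0)$ and consider the closed set
$$\Sigma=\{x:\ X((x,t),r)\ge\varepsilon_0\ \text{ for all }0<r<\sqrt{1+t}\,\}.$$
By (2.2) and (2.3), the $r$-neighbourhood of any bounded part of $\Sigma$ has measure $O(r^2)$. So $\mathcal H^{d-1}(\Sigma)=0$, and almost every line in any given direction misses $\Sigma$. Hence the open set $\mathbb R^d\setminus\Sigma$ is connected and has full measure.

If $x\notin\Sigma$, there is $r$ such that $X((x,t'),r)<\varepsilon_0$ for $t'$ slightly larger than $t$. Lemma 5, applied to $u_n$, shows that the spatial derivatives of $u$ are bounded in a space-time neighbourhood of $(x,t)$. There (2.1) holds.

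Join any $x\notin\Sigma$ to a point of $B_1$ by a path that avoids $\Sigma$. Apply (U) on a thin neighbourhood of the path and a short time interval around $t$. This gives $\omega(x,t)=0$.

Thus $\omega=0$ almost everywhere, and $u(t)$ is harmonic for almost every $t$. Then $u(t)=G_ru(t)\to0$ as $r\to\infty$. So $u=0$, which contradicts $X(0,1)\ge\eta$. ∎

### 4.2. Enlarging a regular ball

**Proposition 8.** *Let $u_n\in\mathcal S_A([-3,0])$ satisfy $|u_n|\le1$ on $B_3\times[-2,0]$, and let $u_n(0)\to0$ in $\mathcal D'(\mathbb R^d)$. For each $K\ge1$ there is $h>0$ such that, for all large $n$,*
$$|u_n|\le1/h\quad\text{on }Q((x,0),h/4)\quad\text{whenever }|x|^2\le K .$$

*Proof.* In this proof $C$ may depend on $d,A,K$, but not on $h$, $n$, or the parameter $\kappa$ below. Put
$$N=3(d+6),\qquad\theta=(32KN)^{-1/2},\qquad L=1+16/\theta .$$
We choose a small $\eta\in(0,\varepsilon_0]$, then a small $h$, and then take $n$ large. Let $\Lambda=N\log(1/h)$ and $\kappa_*=K/\log(1/h)$.

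For $0\le\kappa\le\kappa_*$ and $h-1\le t\le0$, define
$$s=h-t,\qquad b=1+\kappa\log\frac1s-|x|^2,\qquad\zeta=\frac bs,\qquad\Omega_\kappa=\{(x,t):\zeta\ge\Lambda\}.$$
The time slices of $\Omega_\kappa$ are balls. On $\Omega_\kappa$ we have
$$1\le b+|x|^2\le1+K,\qquad\Lambda h\le\Lambda s\le b\le1+K.\tag{4.1}$$

*Step 1: the weight.* On $\Omega_\kappa$ let
$$\varphi=F(\zeta),\qquad F(\zeta)=\frac1{32}\int_0^\zeta\xi^{1/\Lambda}d\xi,\qquad\mu=\frac1{2s}+\frac1{32\Lambda sb}.$$
We check (3.1) for small $h$. Since $1\le\zeta\le h^{-2}$, we have $\frac1{32}\le F'\le\frac1{16}$. Also $F''=F'/(\Lambda\zeta)$, and
$$\nabla\zeta=-\frac{2x}s,\qquad\nabla\zeta_t=-\frac{2x}{s^2},\qquad\zeta_t=\frac{b+\kappa}{s^2},\qquad\zeta_{tt}=\frac{2b+3\kappa}{s^3}.$$
Thus $\varphi_t\ge0$ and $4\nabla^2\varphi\ge-(8F'/s)\,\mathrm{Id}\ge-\mu\,\mathrm{Id}$. These give the first two conditions. Next,
$$V=F'\big(\zeta_t+F'|\nabla\zeta|^2\big)=\frac{F'(b+\kappa+4F'|x|^2)}{s^2}\ge\frac{F'}{8s^2},$$
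and
$$\begin{aligned}W+\Delta^2\varphi&=F''\big(\zeta_t+2F'|\nabla\zeta|^2\big)^2+\frac{F'(2b+3\kappa)+16F'^2(1-2F')|x|^2}{s^3}\\&\ge\frac{F''}{F'^2}V^2+\frac{2V}s\ \ge\ \Big(\frac1{8\Lambda sb}+\frac2s\Big)V=4\mu V .\end{aligned}$$

It remains to bound the lower-order terms. We have
$$\Delta\varphi=\frac{4|x|^2F'(\zeta)}{\Lambda sb}-\frac{2dF'(\zeta)}s,\qquad|\nabla^k(F'(\zeta))|\le\frac C{\Lambda b^k}\quad(k=1,2).$$
Hence $|\Delta^2\varphi|+|\Delta\mu|\le C/(\Lambda sb^3)\le C\mu b^{-2}$. By (4.1),
$$\mu+b^{-2}\le\frac C{\Lambda s^2}\le\frac{CV}\Lambda.\tag{4.2}$$
So $|\Delta^2\varphi|+|\Delta\mu|+3\mu^2\le\mu V$ for small $h$. This proves (3.1).

*Step 2: the continuity argument.* For $z\in\Omega_\kappa$ define the local scale $r=r_\kappa(z)=\theta\mu^{-1/2}$. The definition of $\mu$, the bound (4.2), and $\kappa\Lambda\le KN$ give, for small $h$,
$$r\ge h,\qquad r^2\le s,\qquad\kappa r^2\le sb.\tag{4.3}$$
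Let
$$m_n(\kappa)=\max_{z\in\Omega_\kappa}X_n(z,r_\kappa(z)).$$
This function is continuous in $\kappa$. It is upper semicontinuous because the set of pairs $(z,\kappa)$ with $z\in\Omega_\kappa$ is compact. It is lower semicontinuous because every point of $\Omega_\kappa$ is a limit of points where $\zeta>\Lambda$.

Let $z=(x,t)\in\Omega_\kappa$ with $|x|\le2$. Use $|u_n|\le1$ on $B_3$, and Lemma 4(ii) outside $B_3$. For small $h$ this gives
$$X_n(z,r)\le Cr^2\le C/\Lambda\le\eta/2.\tag{4.4}$$
In particular $m_n(0)\le\eta/2$. We claim that for all large $n$ and all $\kappa\in[0,\kappa_*]$,
$$m_n(\kappa)\le\eta\quad\Longrightarrow\quad m_n(\kappa)\le\eta/2.\tag{4.5}$$

Given (4.5), continuity yields $m_n(\kappa_*)\le\eta/2$. If $|x|^2\le K$, then $(x,0)\in\Omega_{\kappa_*}$, because $\zeta\ge1/h$ there. Lemma 5 and $r\ge h$ then prove the proposition.

To prove (4.5), assume $m_n(\kappa)\le\eta$.

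*Step 3: the vorticity is small away from the boundary.* By Lemma 5,
$$|\nabla^ku_n|\le C_k\eta^{1/2}r^{-1-k}\quad\text{on }Q(z,r/4),\qquad z\in\Omega_\kappa.\tag{4.6}$$
Since $r^{-2}=\theta^{-2}\mu$, we can fix $\eta=\eta(d,A,K)$ so that (3.2) holds on $\Omega_\kappa$.

Apply Lemma 6 on $[h-1,0]$ with $\chi=\chi_0(\zeta/\Lambda)$. The term at $t=h-1$ vanishes. The function $g$ is supported in $\{\Lambda\le\zeta\le2\Lambda\}$, and $g\le Ch^{-4}$ by (4.3) and (4.6).

The term at $t=0$ tends to zero as $n\to\infty$, for fixed $h$ and uniformly in $\kappa$. Indeed, let $\psi_\lambda$ be a mollifier supported in $B_\lambda$, with $\lambda<h/4$. On the top slice of $\Omega_\kappa$, (4.6) gives
$$|\omega_n(0)|\le Ch^{-3}\lambda+|\psi_\lambda*\omega_n(0)| .$$
The last term tends to zero locally uniformly, and $\lambda$ is arbitrary.

Since $F'\geq\frac1{32}$, we have $e^{2F(2\Lambda)-2F(8\Lambda)}\le e^{-3\Lambda/8}\le h^{d+7}$. Also $\mu\ge\frac12$. So for large $n$, Lemma 6 gives
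$$\iint_{\{\zeta\ge8\Lambda\}}|\omega_n|^2\le Ch^{-8}h^{d+7}=Ch^{d-1}.\tag{4.7}$$

*Step 4: returning to the boundary.* Let $z=(x,t)\in\Omega_\kappa$, and let $s,b,r$ be the values at $z$. By (4.4) we may assume $|x|>2$. Then $\kappa\log(1/s)\ge3$, so $s\le h^{3/K}\le\Lambda^{-2}$ for small $h$. With (4.1) this gives $\mu\le(\Lambda s)^{-2}$, that is,
$$r\ge\theta\Lambda s .$$

Move inward to $z'=(x-Lr\,x/|x|,\,t)$; note that $Lr\le1$ for small $h$. Let $(y,t')\in Q(z',r)$ and $s'=h-t'$. Then $s\le s'\le s+r^2\le2s$ and $|x|^2-|y|^2\ge(L-1)r$. By (4.3),
$$b(y,t')\ge b-\frac{\kappa r^2}s+(L-1)r\ge(L-1)r .$$
Hence $\zeta(y,t')\ge(L-1)r/(2s)\ge8\Lambda$. So $Q(z',r)\subset\{\zeta\ge8\Lambda\}$, and (4.7) with $r\ge h$ yields
$$r^{2-d}\iint_{Q(z',r)}|\omega_n|^2\le Ch .$$

By (2.2), $X_n(z,r)\le C(1+L)^{d+1}X_n(z',r)$. The numbers $L$ and $\eta$ were fixed before $h$. Lemma 7 therefore gives $X_n(z,r)\le\eta/2$ if $h$ is small enough. This proves (4.5). ∎

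### 4.3. Conclusion

*Proof of Theorem 1.* Normalize $r=1$ and $(x_0,t_0)=0$. If the theorem fails, there are $u_n\in\mathcal S_A([-1,0])$ with
$$\sup_{B_1}|G_1u_n(0)|\le1/n,\qquad\|u_n\|_{L^\infty(Q(0,1/n))}>n .$$
By Lemma 4(ii), $E_1\le CE_{1/2}\le CA^4$ for $t\ge-\frac34$. So a subsequence of $u_n(0)$ converges weakly in $L^2(w)$ to some $U$. The real-analytic function $G_1U$ vanishes on $B_1$, hence everywhere. Thus $U=0$.

By (2.3) there are $r_0=r_0(d,A)\in(0,\frac12)$ and points $x_n\in B_1$ with $X_n((x_n,0),r_0)\le\varepsilon_0$. Put $\lambda=r_0/12$. By Lemma 5, the solutions $\lambda u_n(x_n+\lambda x,\lambda^2t)$ satisfy the hypotheses of Proposition 8.

Apply that proposition with $K=\lambda^{-2}$ at the points $-x_n/\lambda$. It gives $|u_n|\le(\lambda h)^{-1}$ on $Q(0,\lambda h/4)$ for all large $n$. This is a contradiction. ∎

*Proof of Corollary 2.* By (1.1), Theorem 1 applies at every $x_0$ with one common $r$. So $u$ is bounded on $\mathbb R^d\times(t_0-\delta^2r^2,t_0]$.

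For later times, Lemma 4(i) and Gronwall's inequality give
$$X((x,t_0+\rho^2),\rho)\le Ce^{CA^2}\rho^2\|u(t_0)\|_\infty^2 .$$
Lemma 5 then bounds $\|u(t_0+\rho^2)\|_\infty$ uniformly for small $\rho$.

Condition (1.1) holds for every element of $VMO^{-1}$, and of $\dot B^{-1}_{\infty,q}$ with $q<\infty$. Bounded weak solutions on $\mathbb R^d$ are smooth, which gives the last assertions. ∎

## 5. Proof of Theorem 3

This section does not use Section 4.

### 5.1. The outermost point of concentration

**Proposition 9.** *Let $u\in\mathcal S_A([-1,0])$ and $M\ge A$. Suppose $|u|\le M$ on $\mathbb R^d\times J$ for some interval $J\subset[-1,0]$ of length $4M^{-2}$. Then, with $\delta=\exp(-M^{C})$ for a suitable $C=C(d)$,*
$$\|G_\delta u(0)\|_\infty\le\delta\quad\Longrightarrow\quad\|u(0)\|_\infty\le1 .$$

*Proof.* Let $\sigma=M^{-2}$ and $t_j=\inf J+(j+1)\sigma$. By (S),
$$|\nabla^ku|\le C_kM^{k+1}\quad\text{on }\mathbb R^d\times[t_0,t_3].\tag{5.1}$$
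Let $E=E_A$ be the weighted energy at length scale $A$. Lemma 4(i) gives $\partial_tE\le CE$, so
$$E(x,t')\le CE(x,t)\qquad(-1\le t\le t'\le0).\tag{5.2}$$

*Step 1: a tangent regular ball.* Let $\epsilon=M^{-C_1}$, and call $x$ *good* if $E(x,t_1)\le\epsilon$. We have $w_{1/M}\le M^{2d}w_A$. So for good $x$ and $t\in[t_2,0]$, (5.2) gives $X((x,t),1/M)\le CM^{2d}\epsilon$. Fix $C_1=C_1(d)$ so large that Lemma 5 applies and yields
$$|u|+|\nabla u|+|\nabla^2u|\le c_0\quad\text{on }B(x,\tfrac1{4M})\times[t_2,0],\qquad x\text{ good}.\tag{5.3}$$
If every point is good, we are done.

Suppose not. Since $u(t_1)\in L^2$, the set $\{E(\cdot,t_1)\ge\epsilon\}$ is compact and nonempty. Let $x_*$ be a point of it with largest first coordinate. Put
$$L=M^4/\epsilon,\qquad R=M^9L,\qquad\delta=e^{-R^2},$$
and translate so that $x_*=(-R,0,\dots,0)$. Then every point of $B_R$ is good. We will contradict $E(x_*,t_1)\ge\epsilon$.

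*Step 2: the final time.* Let $x\in B_R$. In the convolution $G_\delta u(x,0)$, use (5.3) for $|y|<1/(4M)$. For $|y|\ge1/(4M)$, use $G_\delta(y)\le\delta w_A(y)$ and $E(x,0)\le C$. This gives $|u(x,0)-G_\delta u(x,0)|\le C\delta$.

By hypothesis, $|u(0)|\le C\delta$ on $B_R$. Interpolating with the bound on $\nabla^2u$ in (5.3), we get
$$|\omega(0)|^2\le C\delta\quad\text{on }B_R.\tag{5.4}$$

*Step 3: the weight.* Let $\mu(t)$ be smooth and nonincreasing, equal to $C_2M^2$ for $t\le t_3$ and to $1$ for $t\ge t_4$. Choose $C_2=C_2(d)$ so that (5.1) implies (3.2) on $\mathbb R^d\times[t_0,t_3]$. Note that $\int_{t_0}^0\mu\le C$.

Define $a(t)$ on $[t_0,0]$ by
$$a(t_0)=0,\qquad a'(t)=\tfrac18\exp\Big(-8\int_t^0\mu\Big).$$
Then $c\le a'\le\frac18$, $0\le a\le\frac18$ and $a''=8\mu a'$. Since $\mu$ is nonincreasing, integrating the last identity gives $a'\ge8\mu a$.

Let $\rho(t)$ be smooth and monotone, equal to $(R+L)^2$ for $t\le t_2$ and to $R^2$ for $t\ge t_3$, with
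$$|\rho'|+|\rho''|\le CRLM^4=CR^2M^{-5}.$$
Set
$$b=\rho(t)-|x|^2,\qquad\varphi=a(t)\,b,\qquad\chi=\chi_0(b/M^3).$$
For $t\ge t_3$ the support of $\chi$ lies in $B_R$. So by (5.3), condition (3.2) holds on all of $\operatorname{supp}\chi$.

We check (3.1) there. First, $4\nabla^2\varphi=-8a\,\mathrm{Id}\ge-\mu\,\mathrm{Id}$. Put $V_0=4a^2|x|^2+a'b$. Then $V=V_0+a\rho'$ and
$$W=a''b+(16aa'-32a^3)|x|^2+2a'\rho'+a\rho''\ge8\mu V_0-|\rho'|-|\rho''| .$$
The derivatives of $\rho$ vanish outside $[t_2,t_3]$. On that interval $a\ge c\sigma$, so $V_0\ge cR^2M^{-4}$. Hence $|\rho'|+|\rho''|\le V_0/2$ throughout $\operatorname{supp}\chi$. Also $V_0\ge cM^3\ge3\mu$. It follows that
$$|\nabla\varphi|^2\le V_0\le2V,\qquad W\ge7\mu V_0\ge3\mu V+3\mu^2 .$$
Since $\Delta\mu=0$, this proves (3.1).

*Step 4: the contradiction.* Apply Lemma 6 on $[t_0,0]$. We have $\varphi=0$ at $t=t_0$, and $2\varphi\le M^3$ on the support of $g$. At $t=0$ we have $2\varphi\le R^2/4$, and (5.4) applies. All other factors are at most $R^C$, by (5.1) and (5.3). Therefore
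$$\iint e^{2\varphi}|\chi\omega|^2\le R^Ce^{M^3}.$$
On $B(x_*,L/2)\times[t_1-\sigma/2,t_1]$ we have $b\ge RL$, $\chi=1$ and $2\varphi\ge c\sigma RL\ge L^2$. So at some time $t\in[t_1-\sigma/2,t_1]$,
$$\|\omega(t)\|_{L^2(B(x_*,L/2))}\le e^{-L}.$$

At this time, (2.4) gives
$$|u|\le\frac A{\sqrt L}+C\int_0^{\sqrt L}G_{2\lambda}|\omega|\,d\lambda .$$
The part of $\omega$ inside $B(x_*,L/2)$ contributes a function of $L^2$ norm at most $C\sqrt Le^{-L}$. By (5.1), the remaining part contributes at most $C\sqrt LM^2e^{-cL}$ pointwise on $B(x_*,L/4)$. Outside $B(x_*,L/4)$ we use $|u|\le M$ and $\int_{|y|>L/4}w_A\le CA/L$. Altogether,
$$E(x_*,t)\le CM^3/L=C\epsilon/M .$$
By (5.2), $E(x_*,t_1)\le C\epsilon/M<\epsilon$. This is a contradiction. ∎

### 5.2. Intervals of regularity

The existence of a regular interval in $L^\infty_tL^3_x$ is in [T]. Pigeonholing over scales is used for a related purpose in [P2].

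**Lemma 10.** *Let $u\in\mathcal S_A([-4,0])$. An interval $J$ as in Proposition 9 exists*

*(a) with $M=\exp(A^{C(d,q)})$, if $2\le q<\infty$ and $\|u\|_{L^\infty_t\dot B^{-1}_{\infty,q}}\le A$;*

*(b) with $M=A^{C(p)}$, if $d=3$, $3<p<\infty$ and $\|u\|_{L^\infty_t\dot B^{-1+3/p}_{p,\infty}}\le A$.*

*Proof.* By Lemma 5, it suffices to find $r\ge8/M$ and $[t-r^2,t]\subset[-1,0]$ such that $X((x,t),r)\le\varepsilon_0$ for all $x$. We use the fact that, for $r\le1$, the interval $[-1,0]$ contains at least $1/(2r^2)$ nonoverlapping intervals of length $r^2$.

(a) Put $\beta(r,t)=r\|G_ru(t)\|_\infty$ and $\nu=\varepsilon_0A^{-4}$. By hypothesis,
$$\int_0^\infty\!\int_{-1}^0\beta(\nu r,\tau)^q\,d\tau\,\frac{dr}r\le A^q .$$
So some $r\in[\exp(-(A/\nu^2)^q),1]$ satisfies $\int_{-1}^0\beta(\nu r,\tau)^q\,d\tau\le\nu^{2q}$. By Hölder's inequality and pigeonholing, some $[t-r^2,t]\subset[-1,0]$ satisfies
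$$\int_{t-r^2}^t\beta(\nu r,\tau)^2\,d\tau\le2r^2\nu^4 .$$
By Lemma 4(iii) and (iv), for all $x$,
$$X((x,t),r)\le C\nu^2A^8+C(\nu r)^{-2}r^2\nu^4\le C\varepsilon_0^2\le\varepsilon_0 .$$

(b) Put $\nu=A^{-2}$. Lemma 4(iv) gives $D_1\ge cA^4E_1-CA^4\,w*|G_\nu u|^2$. With Lemma 4(i), this yields
$$\partial_tE_1+A^3E_1\le CA^4\,w*|G_\nu u|^2 .$$
Integrate from $t=-3$, where $E_1\le CA^4$. For $t\in[-2,0]$ we get
$$E_1(x,t)\le CA^4e^{-A^3}+\Phi(x),\qquad\Phi=CA^4\int_{-3}^0w*|G_\nu u|^2\,d\tau .$$

Since $\|G_\nu u\|_p\le A/\nu$, we have $\|\Phi\|_{p/2}\le CA^{10}$. Also, $\Phi$ varies by at most a constant factor on each unit ball. Hence the set $Z=\{\Phi\ge\varepsilon_0/2\}$ is covered by $A^{C(p)}$ unit balls.

Lemma 5 gives $|u|\le1$ on $(\mathbb R^3\setminus Z)\times[-1,0]$. Lemma 4(iii) gives $\int_{-1}^0\int_Z|u|^4\le A^{C_3}$, with $C_3=C_3(p)$.

For $r\le1$, choose $[t-r^2,t]\subset[-1,0]$ with $\int_{t-r^2}^t\int_Z|u|^4\le2r^2A^{C_3}$. Since $\|w_r\|_{L^2}=Cr^{-3/2}$, Cauchy–Schwarz gives, for all $x$,
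$$X((x,t),r)\le Cr^2+Cr^{-3/2}\cdot r\cdot(r^2A^{C_3})^{1/2}\le CA^{C_3/2}r^{1/2}.$$
This is at most $\varepsilon_0$ for a suitable $r=A^{-C(p)}$. ∎

### 5.3. Counting scales

*Proof of Theorem 3.* After replacing $A$ by a fixed power of itself, we may assume that $A$ is large and $u\in\mathcal S_A([0,T])$. Take $M$ from Lemma 10 and $\delta=\exp(-M^C)$ from Proposition 9.

Let $\lambda$ satisfy
$$\|u(t)\|_\infty^{-1}<\lambda\le\sqrt t/2,$$
where the left side is $0$ if $u(t)$ is unbounded. If there is no such $\lambda$, then $\sqrt t\,\|u(t)\|_\infty\le2$ and we are done.

The solution $u_\lambda(x,\tau)=\lambda u(\lambda x,t+\lambda^2\tau)$ is defined on $[-4,0]$ and has the same critical bounds as $u$. It satisfies $\|u_\lambda(0)\|_\infty>1$. By Lemma 10 and Proposition 9, $\|G_\delta u_\lambda(0)\|_\infty>\delta$. Equivalently,
$$\delta\lambda\,\|G_{\delta\lambda}u(t)\|_\infty>\delta^2 .$$
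Raise this to the power $q$ and integrate against $d\lambda/\lambda$:
$$\|u(t)\|^q_{\dot B^{-1}_{\infty,q}}\ge\delta^{2q}\log\frac{\sqrt t\,\|u(t)\|_\infty}2 .$$
In case (a), $\delta^{-2q}\le\exp\exp(A^C)$ and the left side is at most $A^q$. In case (b), $\delta^{-2q}\le\exp(A^C)$. This gives both stated bounds. The last assertion of (b) follows from the embeddings recalled in Section 1. ∎
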